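\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{Thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\TT}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\mathscr H}
\newcommand{\D}{\mathscr D}
\newcommand{\sg}{\mathfrak s}
\newcommand{\p}{\mathfrak p}
\newcommand{\Nm}{\mathrm N}
\newcommand{\Sh}{\mathrm{Sh}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\As}{As}

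\begin{document}

\title{Archimedean Darmon points over dihedral extensions of degree eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a modular elliptic curve with non-integral $j$-invariant over a totally real field. We prove that the archimedean points of Darmon, Logan and G\"artner on $E$ are algebraic after projection to any ring class character whose field lies in an abelian extension of a CM field. For an ATR extension these are the characters of order dividing four; in order four the field is not abelian over the base. The points are defined over the predicted field and satisfy the Gross--Zagier non-vanishing criterion. The proof compares Kudla--Millson theta integrals on different quaternionic Shimura varieties.
\end{abstract}

\maketitle

\section{Introduction}

Two facts enter the construction of a Heegner point. An Abel--Jacobi integral produces a complex point of an elliptic curve, and complex multiplication shows that this point is algebraic. Darmon and Logan (\cite{DL} and \cite{Da}, chapter 8) found that the integral still makes sense for an ATR extension $K$ of a totally real field $F$, that is, a quadratic extension with exactly one complex place. The CM point becomes a real torus in a Hilbert modular variety. This torus is not an algebraic cycle, yet its Abel--Jacobi image appears to be a point defined over a ring class field of $K$.

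G\"artner \cite{Ga} extended the construction to all quadratic extensions of mixed signature. Let $\tau_1,\dots,\tau_d$ be the real places of $F$, and suppose that those which split in $K$ are $\tau_2,\dots,\tau_r$, with $r\geq2$. Let $B\supset K$ be a quaternion algebra whose split real places are $\tau_1,\dots,\tau_r$, and let $E/F$ be a modular elliptic curve. Assuming Yoshida's period conjecture, G\"artner attaches a point $P_b^\beta\in E(\C)$ to each $b\in\widehat B^\times$ and each sign character $\beta$. He conjectures that these points lie in $E(K^{\mathrm{ab}})$ and obey a reciprocity law (\cite{Ga}, Conjecture 5.1.1). He also conjectures that, for the right algebra $B$, their $\chi$-components are all torsion if and only if $L'(E/K,\chi,1)=0$ (Conjecture 5.4.4).

For the $p$-adic analogues over real quadratic fields, algebraicity is known for genus characters \cite{BD,LV,LMH}. The proofs use Hida families, which have no archimedean counterpart. In the archimedean case there are numerical verifications \cite{DL,GM}, and comparisons with Heegner points have been proposed \cite{DRZ,GRZ}.

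In this paper we treat characters of order four. If $\chi$ is a ring class character of $K$, let $K_\chi$ be the cyclic extension of $K$ which it cuts out. CM points are defined over abelian extensions of CM fields, so they can reach $K_\chi$ only under the condition
\begin{equation}\label{CM}\tag{CM}
K_\chi\text{ is contained in an abelian extension of a CM field.}
\end{equation}
This condition forces $\chi^4=1$, and is equivalent to $\chi^4=1$ when $K$ is ATR (Proposition \ref{range}). We prove algebraicity for every such character.

To state the result without Yoshida's conjecture, we attach in \S\ref{points} a point $P_\chi(\phi)\in E(\C)\otimes\Q(i)$ to each ``parametrization'' $\phi$ of the rational cohomology of $E$. Whenever G\"artner's points are defined, their $\chi$-components are of this form. Let $\pi$ be the automorphic representation of $E$ and $\eta_K$ the character of $K/F$.

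\begin{Thm}[\ref{main}]
Assume that $j(E)$ is not integral and that $\chi$ satisfies \eqref{CM}. Let $Y_\chi$ be the sum of the $\chi$- and $\overline\chi$-eigenspaces of $E(K_\chi)\otimes\Q(i)$.
\begin{enumerate}
\item Every point $P_\chi(\phi)$ lies in $Y_\chi$.
\item Some $P_\chi(\phi)$ is non-zero if and only if $L'(E/K,\chi,1)\neq0$ and
$$\mathrm{inv}_v(B)=\eta_{K,v}(-1)\,\varepsilon(\pi_v\times\chi_v,\tfrac12)\qquad\text{for all finite }v.$$
In this case the points $P_\chi(\phi)$ span $Y_\chi$.
\end{enumerate}
\end{Thm}

The original case $B=M_2(F)$ is included. In particular, an individual ATR point is algebraic as soon as the corresponding narrow ring class group is killed by $4$. Every $E$ as above has infinitely many non-torsion algebraic Darmon points with characters of order four (Corollary \ref{last}).

This is not the whole conjecture. We say nothing about characters which fail \eqref{CM}, and we do not compute the constant in the height formula. When $\chi$ has order four we obtain the reciprocity law only for the subgroup of index two of $\mathrm{Gal}(K_\chi/K)$.

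Let us describe the proof. If $\chi$ has order four, then $K_\chi/F$ is dihedral of degree eight, and $\Ind_K^F\chi$ is also induced from a quadratic character of a totally real field $F'$. We pass from Darmon points over $F$ to Darmon points over $F'$, and from these to Heegner points over $F'$. Both steps are instances of one comparison, Theorem \ref{comparison}. It concerns tori in orthogonal groups in four variables, and says that their Abel--Jacobi invariants essentially depend only on a four-dimensional Artin representation.

To prove it we integrate the Kudla--Millson theta series over a chain bounding the torus. The result is a non-holomorphic Hilbert modular form. Its holomorphic part counts intersections, and its non-holomorphic part is governed by a binary theta series. Two different tori can give the same binary theta series. The difference of the two integrals is then a holomorphic form with coefficients in $\Q(i)$, and its $\pi$-component measures the difference of the two Abel--Jacobi invariants.

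Several of these ideas have earlier sources. That one theta series can come from three quadratic fields goes back to Hecke \cite{He}. Theta integrals over chains were studied by Funke and Kudla \cite{FK}, and Bruinier and Ono \cite{BO} related Heegner points to the rationality of mock modular forms. Our tori are those of \cite{BKY}, with another signature. Theta integrals over closed tori are expressed as diagonal restrictions in \cite{DHRV,Br2,DJ}.

\section{Quaternionic Shimura varieties}

\subsection{Notation and quoted results}

Throughout, $F$ is totally real of degree $d\geq2$ and is embedded in $\overline\Q\subset\C$ by $\tau_1$. We write $\A$ for its adeles and use hats for finite adeles. Haar measures give rational volume to open compact subgroups. We set $k=\Q(i)$, so that $\C/k=(\R/\Q)\otimes k$.

The curve $E/F$ is modular and $j(E)$ is not integral. Thus the representation $\pi$ of $\mathrm{PGL}_2(\A)$ is special at some finite place, and in particular it is not dihedral. These hypotheses persist over a totally real quadratic extension.

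For $D\in F^\times$ let $\eta_D$ be the character of $F(\sqrt D)$, let $E^D$ be the twist of $E$, and set
$$e_v(D)=\eta_{D,v}(-1)\,\varepsilon(\pi_v\otimes\eta_{D,v},\tfrac12).$$
The root number of $E^D$ is $\prod_ve_v(D)$. We have $e_v=1$ at the good places and $e_v(D)=-\sgn_vD$ at the real places. The function $e_v$ takes both values when $\pi_v$ is special.

\begin{theorem}\label{quoted}
\begin{enumerate}
\item \textup{(\cite{W2}, \cite{FH})} Prescribe square classes at finitely many places, including the real and the bad ones. There are infinitely many $D\in F^\times/F^{\times2}$ in these classes such that $E^D$ has analytic rank at most one. In particular $L(E^D,1)\neq0$ for these $D$ if the prescribed root number is $+1$.
\item \textup{(\cite{Zh}, \cite{YZZ}, \cite{Ne})} If the analytic rank of $E^D$ is at most one, then it is the rank of $E^D(F)$.
\end{enumerate}
\end{theorem}

\subsection{Differential forms}\label{forms}

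Let $A$ be $F$, or $F\times F$, or a totally real quadratic extension of $F$. Let $\Pi$ be the base change of $\pi$ to $A$. Let $B$ be a quaternion algebra over $A$, let $\Sigma$ be its set of split real places, and put $n=|\Sigma|$. With $G=B^\times/A^\times$, viewed as a group over $F$, we set
$$X=(\C\smallsetminus\R)^\Sigma,\qquad \Sh_H=G(F)\backslash X\times G(\widehat F)/H.$$
The level $H$ is always sufficiently small, and is a product when $A=F\times F$. For $v\in\Sigma$ let $t_v$ be the involution $z_v\mapsto\overline z_v$.

Consider the $n$-forms, of any level, whose components lie in the Jacquet--Langlands transfer $\Pi^B$ of $\Pi$; we put $\Pi^B=0$ if there is no transfer. These forms are closed, and have degree one in each variable $z_v$. Let $\HH_B$ be the $\Q$-space of those whose periods over compact cycles are rational. We use two consequences of the theorems of Matsushima--Shimura and Harder (see \cite{MS} and \cite{Fr}).

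First, each of the $2^n$ common eigenspaces of the $t_v^*$ in $\HH_B$ is a $\Q$-form of the finite part of $\Pi^B$.

Second, if $A$ is a field, the cohomology of $\Sh_H$ in degree less than $n$ comes from one-dimensional automorphic representations. So for every good prime $\p$ of $A$, of norm $q$, the operator
$$\mathcal E_\p=T_\p^2-(q+1)^2$$
kills $H_{n-1}(\Sh_H,\Q)$. On the forms of level $H$ in $\HH_B$ it acts by the non-zero integer $\mathcal E_\p(\Pi)=a_\p^2-(q+1)^2$.

\section{Toric orbits}

\subsection{Abel--Jacobi invariants}

A \emph{pair} $(\K,\Psi)$ over $A$ consists of a quadratic algebra $\K/A$, which is a field over each factor of $A$, and of a character $\Psi$ of $T(F)\backslash T(\A)$ with $\Psi^4=1$, where $T=\K^\times/A^\times$. We also mark a place $w\mid\tau_1$ of $A$ which becomes complex in $\K$. If a real place $v$ splits in $\K$, we denote by $\Psi_v(-1)$ the value of $\Psi$ on the non-neutral component of $\K_v^\times/A_v^\times\simeq\R^\times$.

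We call $B$ \emph{adapted} if it contains $\K$ and if $\Sigma$ consists of $w$ and the real places split in $\K$. Choose an oriented orbit
$$\mathscr T=\{z_w\}\times\prod_{v\in\Sigma\smallsetminus\{w\}}\gamma_v\subset X$$
of $T(F_\infty)^\circ$; it has dimension $n-1$. Put $H_T=H\cap T(\widehat F)$ and
$$C=\mathrm{vol}(H_T)\sum_t\Psi(t)\,[t_\infty\mathscr T,t_f],\qquad t\in T(F)\backslash T(\A)/T(F_\infty)^\circ H_T.$$
Here the bracket is the cycle on $\Sh_H$ given by the compact quotient of $t_\infty\mathscr T$ by $T(F)\cap T(F_\infty)^\circ H_T$. The cycles $C$ are compatible with change of level.

Let $\p$ be a good prime of the factor of $A$ to which $w$ belongs. By \S\ref{forms}, applied to this factor, $\mathcal E_\p C=\partial\Delta$ for a compact chain $\Delta$ with coefficients in $k$. For $\omega\in k\HH_B$ of level $H$ we define
$$J(\omega)=\mathcal E_\p(\Pi)^{-1}\int_\Delta\omega\ \in\C/k.$$
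This does not depend on $\Delta$ or $H$. It does not depend on $\p$ either, since the operators $\mathcal E_\p$ commute.

\begin{lem}\label{equivariance}
The map $J$ does not change when $\gamma_v$ moves in its half-plane. Moreover
$$J([\cdot t]^*\omega)=\Psi(t)^{-1}J(\omega)\quad(t\in T(\widehat F)),\qquad J(t_v^*\omega)=\Psi_v(-1)J(\omega)\quad(v\in\Sigma\smallsetminus\{w\}).$$
\end{lem}

\begin{proof}
A motion of $\gamma_v$ sweeps out a chain on which $z_w$ is locally constant, and $\omega$ vanishes on this chain. The first formula is a change of variable. For the second, diagonalize $\K_v$ and take $\gamma_v=i\R_{>0}$. On this orbit $t_v$ agrees with the action of $-1\in\K_v^\times/A_v^\times$.
\end{proof}

For $\sg=\pm1$ let $\HH_B^\sg$ be the eigenspace $t_w^*=\sg$. Any two orbits $\mathscr T$ differ by motions as above and by involutions $t_v$. Any two embeddings of $\K$ are conjugate. Hence $J(k\HH_B^\sg)$ depends on neither choice.

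\begin{definition}
We set $\D^\sg(\K,\Psi)=\sum_BJ(k\HH_B^\sg)\subset\C/k$, the sum being over the adapted algebras.
\end{definition}

If $J\neq0$, its composite with a suitable $k$-linear map $\C/k\to k$ is a non-zero equivariant linear form. By the theorem of Tunnell and Saito \cite{Tu,Sa} this forces
\begin{equation}\label{TS}\tag{TS}
\mathrm{inv}_v(B)=\eta_{\K,v}(-1)\,\varepsilon(\Pi_v\times\Psi_v,\tfrac12)\qquad\text{for all finite places $v$ of $A$}.
\end{equation}
So at most one algebra contributes to $\D^\sg$. The right hand side of \eqref{TS} is $1$ when $\Pi_v$ is unramified or $v$ splits in $\K$. If $A$ is a field, the product formula shows that an adapted $B$ satisfying \eqref{TS} exists if and only if $L(E/\K,\Psi,s)$ has root number $-1$.

\subsection{Darmon's points}\label{points}

Take $A=F$ and write $(K,\chi)$ for the pair. A \emph{parametrization} is a $\Q$-linear map $\phi:H^1(E(\C),\Q)\to\HH_B$ which carries complex conjugation to $t_{\tau_1}^*$. We define
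$$P_\chi(\phi)=J\circ\phi\ \in\ \mathrm{Hom}_\Q\bigl(H^1(E(\C),\Q),\C/k\bigr)=E(\C)\otimes k.$$
Fix generators of the two eigenlines of complex conjugation in $H^1(E(\C),\Q)$. A point of $E(\C)\otimes k$ then has two \emph{coordinates} in $\C/k$, indexed by $\sg=\pm1$. In these coordinates the $k$-span of the $P_\chi(\phi)$, for $B$ satisfying \eqref{TS}, is $\D^+(K,\chi)\oplus\D^-(K,\chi)$.

Let us compare with \cite{Ga}. Under the hypotheses of \S3 of that paper, the form integrated there is $\Omega_1^+\omega^++\Omega_1^-\omega^-$. Here $\Omega_1^\pm$ are the periods of $E$ at $\tau_1$, and $\omega^\pm\in\HH_B^\pm$ are non-zero forms with signs $\beta$ at $\tau_2,\dots,\tau_r$. The couple $(\omega^+,\omega^-)$ is a parametrization $\phi$. For $\beta=\chi_\infty$, the sum
$$\sum_a\chi(a)\otimes P^\beta_{ab}$$
over the ring class group attached to $b$ is a non-zero rational multiple of $P_\chi([\cdot b]^*\phi)$. The translates of $\omega^\pm$ span their eigenspaces. So all these sums vanish if and only if all the $P_\chi(\phi)$ do.

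\subsection{Products and CM points}

\begin{lem}\label{product}
Let $(K\times L,\chi\times\chi')$ be a pair over $F\times F$, with $w$ in the first factor. Then $\D^\sg(K\times L,\chi\times\chi')$ equals $\D^\sg(K,\chi)$ if $L(E/L,\chi',1)\neq0$, and is zero otherwise.
\end{lem}

\begin{proof}
We have $B=B_1\times B_2$, $C=C_1\times C_2$ and $J(\omega_1\wedge\omega_2)=\pm J(\omega_1)\int_{C_2}\omega_2$. The last integral lies in $k$ and is a toric period of $\pi^{B_2}$. At a split real place the local functional is the Mellin transform of the Whittaker function, which is non-zero on the vector of weight two. By Waldspurger's theorem \cite{W1}, the integral is therefore non-zero for some $B_2$ and $\omega_2$ if and only if $L(E/L,\chi',1)\neq0$.
\end{proof}

If $DD'$ is not a square, we denote by $[D,D']$ the field $F(\sqrt{DD'})$ together with the genus character $\eta_D\circ\Nm$. This character induces to $\eta_D\oplus\eta_{D'}$, and \eqref{TS} reads $\mathrm{inv}_v(B)=e_v(D)e_v(D')$.

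We regard $E^D(F)$ as a subgroup of $E(F(\sqrt D))$. Complex conjugation acts on it by $\sgn\tau_1(D)$, so only the coordinate of that index can be non-zero. Let $\mathscr M(D)\subset\C/k$ be the $k$-span of the coordinates of $E^D(F)$ if $E^D$ has analytic rank one, and let $\mathscr M(D)=0$ otherwise.

\begin{lem}\label{heegner}
Suppose that $DD'$ is totally negative and that $L(E^{D'},1)\neq0$. Then $\D^\sg[D,D']=\mathscr M(D)$ for $\sg=\sgn\tau_1(D)$.
\end{lem}

\begin{proof}
Here $\Sh_H$ is a Shimura curve, $C$ is a CM divisor, and $t_{\tau_1}$ is the complex conjugation of the canonical model \cite{MSh}. By Faltings' theorem, $\HH_B$ is spanned by the images of the parametrizations which come from $F$-morphisms $\mathrm{Jac}(\Sh_H)\to E$. As $\mathcal E_\p$ kills the Hodge classes, the corresponding points are the Heegner points of \cite{YZZ}. By Shimura's reciprocity law they lie in $(E^D(F)\oplus E^{D'}(F))\otimes\Q$, and $E^{D'}(F)$ is finite by Theorem \ref{quoted}. By the Gross--Zagier formula (\cite{YZZ}, Theorem 1.2), one of them is non-zero if and only if $L(E^D,s)L(E^{D'},s)$ has a simple zero at $s=1$.
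\end{proof}

\section{A comparison on orthogonal Shimura manifolds}

\subsection{Statement}

In this section $[A:F]=2$, and $\eta$ is the character of $A/F$. It is trivial at infinity.

\begin{definition}
A pair $(\K,\Psi)$ is \emph{balanced of sign $\sg$} if the following conditions hold.
\begin{enumerate}
\item The place $w'\neq w$ above $\tau_1$ splits in $\K$, and $\Psi_{w'}(-1)=-\sg$.
\item For $j>1$, the two places $v,v'$ above $\tau_j$ either both become complex, or both split and satisfy $\Psi_v(-1)\Psi_{v'}(-1)=-1$.
\end{enumerate}
The pair \emph{descends} if the adapted algebra satisfying \eqref{TS}, when there is one, has the form $B_0\otimes_FA$.
\end{definition}

\begin{theorem}\label{comparison}
Let $(\K,\Psi)$ and $(\K',\Psi')$ be balanced pairs of sign $\sg$ over $A$ and $A'$. If they both descend and if $\Ind_\K^F\Psi\simeq\Ind_{\K'}^F\Psi'$, then $\D^\sg(\K,\Psi)=\D^\sg(\K',\Psi')$.
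\end{theorem}

The proof occupies the rest of the section. Fix a balanced pair $(\K,\Psi)$ of sign $\sg$.

\subsection{The reflex field}

A \emph{type} is a set $\{\sigma,\sigma'\}$ of $F$-homomorphisms $\K\to\overline\Q$ which lift the two homomorphisms $A\to\overline\Q$. The Galois set of the four types defines a quartic algebra $N/F$. Passing to the complementary type is an involution of $N$. Let $M$ be its fixed algebra; from now on $\Nm=\Nm_{N/M}$.

Complex conjugation at $\tau_1$ changes exactly one member of each type. Thus $M$ is a field, complex at $\tau_1$. Since $\K$ is a field over each factor of $A$, some Galois element fixes $A$ and changes the other member. So $N$ is a field too. For $j>1$ the field $M$ is real above $\tau_j$, and $N$ is real or complex there according as $\K$ is. For $\xi\in M\otimes\R$ we write $\xi\gg0$ if $\xi$ is positive at all real places.

Let $\TT=\{t\in N^\times:\Nm t\in F^\times\}$, a torus over $F$. Let $h:\K^\times\to\TT$ be the map with components $\sigma(y)\sigma'(y)$. Over $\overline\Q$ one checks the exactness of
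$$1\longrightarrow A^\times\longrightarrow\K^\times\times\mathbf G_m\xrightarrow{\ (y,z)\mapsto zh(y)\ }\TT\longrightarrow1,$$
where $a\in A^\times$ maps to $(a,\Nm_{A/F}a^{-1})$. In particular $\TT/\mathbf G_m=T$. The group $H^1(F,\TT)=M^\times/F^\times\Nm N^\times$ injects into the Brauer group of $A$, and we obtain a Hasse principle:
\begin{equation}\label{hasse}
\text{an element of $M^\times$ lies in $F^\times\Nm N^\times$ as soon as it does so locally everywhere.}
\end{equation}

The formula $zh(y)\mapsto\eta(z)\Psi(y)$ defines a character of $\TT(F)\backslash\TT(\A)$. Extend it to a unitary Hecke character $\psi$ of $N$, and let $\rho=\Ind_N^M\psi$, a representation of the Weil group $W_M$.

For $\lambda\gg0$ in $M^\times$ let $V_\lambda$ be the space $N$ with the quadratic form $Q(x)=\Tr_{M/F}(\lambda\Nm x)$. The torus $\TT$ acts on it by similitudes, with factor $\nu=\Nm$. We recall the dictionary $A_1^2=D_2$ (\cite{KMRT}, \S15). Over $\overline\Q$, a quadratic space of dimension four is the tensor product of the two simple modules of its even Clifford algebra. A maximal torus splits each module into two lines, and the space into four isotropic lines indexed by the types. Consequently:
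\begin{itemize}
\item The even Clifford algebra of $V_\lambda$ is a quaternion algebra $B\supset\K$ over $A$. The map $h$ extends to $B^\times\to\mathrm{GSO}(V_\lambda)$ with $\nu\circ h=\Nm_{A/F}\circ\mathrm{nr}$, and identifies $G$ with $\mathrm{GSO}(V_\lambda)/\mathbf G_m$.
\item The signature of $V_\lambda$ is $(4,0)$ at those $\tau_j$, $j>1$, where $\K$ is complex, and $(2,2)$ at the other real places. So $B$ is adapted.
\item Every adapted algebra $B_0\otimes_FA$ arises in this way. Indeed it is the even Clifford algebra of a quadratic space, and $\K$ puts this space in the form $(N,\Tr\lambda\Nm)$. Adaptedness allows us to make $\lambda\gg0$ by multiplying it by an element of $F^\times\Nm N^\times$.
\end{itemize}

\begin{lem}\label{asai}
If two balanced pairs satisfy $\Ind_\K^F\Psi\simeq\Ind_{\K'}^F\Psi'$, one can identify $M$ with $M'$ and choose $\psi'$ so that $\rho\simeq\rho'$.
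\end{lem}

\begin{proof}
Let $\As\rho$ be the tensor induction of $\rho$ to $W_F$. It is the sum of four lines indexed by the types. The stabilizer of a type acts on its line by the transfer of $\psi$, which by class field theory is $\psi\circ h=\Psi$. Thus $\As\rho\simeq\Ind_\K^F\Psi$.

Now $\As\rho$ is the composite of the homomorphism $W_F\to(\mathrm{GL}_2(\C)\times\mathrm{GL}_2(\C))\rtimes\mathrm{Gal}(M/F)$ defined by $\rho$ with the surjection of this group onto $\mathrm{GO}_4(\C)$. Its similitude character is the restriction of $\det\rho$ to $\A^\times$, that is, of $\psi\,\eta_{N/M}$. The discriminant of $V_\lambda$ is the norm of that of $N/M$, so $\eta_{N/M}$ restricts to $\eta$, as does $\psi$. Hence $\As\rho$ takes values in $\mathrm O_4(\C)$, and its determinant cuts out $M$.

Isomorphic orthogonal representations are conjugate under $\mathrm O_4(\C)$. Lift a conjugating element; if it is improper, this changes the identification of $M'$ with $M$. The two homomorphisms then differ by a cocycle of $W_F$ with values in the kernel $\{(z,z^{-1})\}$. This means that $\rho'\simeq\rho\otimes\zeta$ for a Hecke character $\zeta$ of $M$ trivial on $\A^\times$. As $\zeta\circ\Nm$ is trivial on $\TT'(\A)$, we may divide $\psi'$ by it.
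\end{proof}

\subsection{Orbital integrals at the finite places}

For a Schwartz function $\Phi\in\mathcal S(\widehat N\times\widehat F^\times)$ and $(x,u)\in\widehat N^\times\times\widehat F^\times$, put
$$O_f(x,u)=\int_{\TT(\widehat F)}\Phi(t^{-1}x,u\Nm t)\,\psi(t)\,dt.$$
The integrand has compact support, so $O_f(x,u)$ is a finite $k$-linear combination of values of $\Phi$. The number $\psi(x)^{-1}O_f(x,u)$ depends only on $\xi=u\lambda\Nm x$. We call it $W_\Phi(\xi)$, and we extend $W_\Phi$ by zero to $\widehat M^\times$.

\begin{lem}\label{kirillov}
There is a space $\mathscr K$ of functions on $\widehat M^\times$, depending only on $\rho$, with the following properties. It is the direct sum of its subspaces supported on the cosets of $\widehat F^\times\Nm\widehat N^\times$. The subspace supported on the coset of $\lambda$ consists of the $W_\Phi$.
\end{lem}

\begin{proof}
Let $v$ be a finite place of $F$, and let $\mathscr K_v$ be the space of the functions
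$$W^\phi(\xi)=\int_{N_v^\times}\phi(y,\xi/\Nm y)\,\psi(y)^{-1}\,d^\times y,\qquad\phi\in\mathcal S(N_v\times M_v^\times).$$
Up to the factor $|\xi|^{1/2}$ this is the Kirillov model of the representation with parameter $\rho_v^\vee$ (\cite{JL}, \S\S3--4). Explicitly, at each place of $M$ it is spanned by the smooth functions of compact support and by certain germs at $0$. There are no germs if $\rho^\vee$ is locally irreducible. If $\rho^\vee=\mu_1\oplus\mu_2$ the germs are $\mu_1$ and $\mu_2$, or $\mu_1$ and $\mu_1\cdot\mathrm{ord}$ when $\mu_1=\mu_2$. Truncating $\phi$ in its second variable decomposes $\mathscr K_v$ along the finitely many cosets of $F_v^\times\Nm N_v^\times$.

Let $N_v^\times$ act by $t(y,u)=(ty,u/\Nm t)$. The norm is an open embedding of $N_v^\times/\TT(F_v)$ into $M_v^\times/F_v^\times$. Hence the Schwartz space of $N_v\times\lambda F_v^\times\Nm N_v^\times$ is compactly induced from the $\TT(F_v)$-module $\mathcal S(N_v\times\lambda F_v^\times)$. Integration in stages shows that the $W^\phi$ supported on the coset of $\lambda$ are exactly the local $W_\Phi$.

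For almost all $v$, the characteristic function of $\mathcal O_{N,v}\times\mathcal O_{F,v}^\times$ gives the function $\xi\mapsto\sum\psi(\mathfrak y)^{-1}$, summed over the integral ideals $\mathfrak y$ of norm $(\xi)$. This function is determined by the Euler factors of $\rho$, and it is supported on $\Nm N_v^\times$. We take for $\mathscr K$ the restricted tensor product with respect to these functions.
\end{proof}

\subsection{Theta series}

Let $f$ be a smooth function on $\mathrm{PGL}_2(F)\backslash\mathrm{PGL}_2(\A)$, of parallel weight two and moderate growth. We write the value of its Whittaker function at $\mathrm{diag}(a,1)$, for $a\in\A^\times$, as
$$|a|\,e^{-2\pi\sum_\tau a_\tau}f^a.$$
The orthogonal projection $f_\pi$ of $f$ to $\pi$ is a holomorphic cusp form. We set $\ell(f)=(f_\pi)^1$.

\begin{lem}\label{rational}
Suppose that $f^a$ lies in $k$, is independent of the $|a_\tau|$, and vanishes unless all $a_\tau$ are positive. Then $f$ is holomorphic and $\ell(f)\in k$.
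\end{lem}

\begin{proof}
Apply a lowering operator to $f$, and restrict the result to $\mathrm{SL}_2(\R)^d\,\mathrm{diag}(a_f,1)$. We get a function without non-constant Fourier coefficients. It is left invariant under a congruence subgroup and under the upper unipotent subgroup, and these generate $\mathrm{SL}_2(\R)^d$. So it is constant. Its weight is not zero because $d\geq2$, so it vanishes. By strong approximation $f$ is holomorphic.

On the holomorphic forms of a given level, the projection to $\pi$ is a polynomial in the good Hecke operators. The polynomial can be taken with rational coefficients, since the eigenvalues of $\pi$ are rational and all the others are algebraic. Finally, $(T_vf)^a=f^{a\varpi_v}+q_vf^{a/\varpi_v}$ if $a_v$ is integral, and $(T_vf)^a=0$ otherwise.
\end{proof}

Fix $V=V_\lambda$, with Clifford algebra $B$. Suppose that $V$ has signature $(2,2)$ at $\tau$, and let $v,v'$ be the places of $A$ above $\tau$. We identify the corresponding factor $X_\tau$ of $X$, equivariantly and holomorphically, with the set of couples $(\epsilon,z)$, where $\epsilon=\pm1$ and $z$ is an oriented plane on which $\epsilon Q$ is negative definite. Reversal of the orientation is $t_vt_{v'}$.

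For $(x,u)\in V_\tau\times\R^\times$ we define a $2$-form $\varphi_\tau(x,u)$ on $X_\tau$. Where $\epsilon=\sgn u$, it is $e^{2\pi uQ(x)}$ times the Kudla--Millson form of $(V_\tau,uQ)$; elsewhere it is zero. It is closed, equivariant and of type $(1,1)$, and $t_vt_{v'}$ changes its sign \cite{KM}. Suitably normalized, it is the pull-back of the Gaussian Thom form of the tautological bundle by the section which projects $|u|^{1/2}x$ to $z$ \cite{Br1}. Cartan's formula gives an equivariant $1$-form $\varphi_\tau'$, with the same Gaussian decay, such that
\begin{equation}\label{transgression}
u\,\partial_u\varphi_\tau(x,u)=d\varphi_\tau'(x,u).
\end{equation}
At a definite place we put $\varphi_\tau(x,u)=1$ for $u>0$ and $\varphi_\tau(x,u)=0$ for $u<0$.

We use the Weil representation of $\mathrm{GL}_2(\A)\times\mathrm{GO}(V)(\A)$ on functions of $(x,u)\in V(\A)\times\A^\times$ (\cite{W1} and \cite{YZZ}, \S2.1). Take $\Phi\in\mathcal S(\widehat V\times\widehat F^\times)$ at the finite places. At $\tau$ take $e^{-2\pi uQ(x)}\varphi_\tau(x,u)$, multiplied by an even bump function of $u$. Form the theta series, integrate it against $\eta$ over the centre $F^\times\backslash\A^\times$ of $\mathrm{GO}(V)$, and pull it back by $h$. We obtain a function $\Theta_\Phi$ of parallel weight two and moderate growth on $\mathrm{PGL}_2(F)\backslash\mathrm{PGL}_2(\A)$, with values in the closed $n$-forms on $\Sh_H$.

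The Whittaker function of $\Theta_\Phi$ comes from the terms with $uQ(x)=1$. If the bump functions have the right mass, we get on $X\times\{b\}$
\begin{equation}\label{coefficient}
\Theta_\Phi^a=\sum_x\overline\Phi\Bigl(h(b)^{-1}x,\frac{\nu(h(b))\,a_f}{Q(x)}\Bigr)\bigwedge_\tau\varphi_\tau\Bigl(x,\frac{a_\tau}{Q(x)}\Bigr).
\end{equation}
Here $x$ runs over the anisotropic lines of $V$, and $\overline\Phi(x,u)=\int_{\widehat F^\times}\Phi(z^{-1}x,z^2u)\eta(z)\,dz$.

Let $v$ be a good place of $F$ which splits in $A$, and let $\p\mid v$. Then $V_v=M_2(F_v)$, and the factor at $v$ in \eqref{coefficient} is the characteristic function of the Hecke correspondence $T(a_v)$. The multiplication rule for these correspondences gives, for integral $a_v$,
\begin{equation}\label{eichler}
T_\p\Theta_\Phi^a=\Theta_\Phi^{a\varpi_v}+q_v\Theta_\Phi^{a/\varpi_v}.
\end{equation}
For non-integral $a_v$ we have $\Theta_\Phi^a=0$.

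Let $X_x\subset X$ be the locus where all the planes $z$ are orthogonal to $x$. We call the images of the $X_x\times\{b\}$, for anisotropic $x\in V$, the \emph{special cycles}.

\begin{lem}\label{limit}
Let $\Phi$ be $k$-valued, and let $\Delta$ be a compact $n$-chain with coefficients in $k$ whose boundary meets no special cycle. Multiply $a_\infty$ by a real number $y\to+\infty$. Then $\int_\Delta\Theta_\Phi^a$ tends to an element of $k$, which is zero unless all $a_\tau$ are positive.
\end{lem}

\begin{proof}
Lift the simplices of $\Delta$ to $X\times G(\widehat F)$. On these lifts all but finitely many of the sections occurring in \eqref{coefficient} stay away from zero. By Gaussian decay their total contribution tends to $0$. The other terms are pull-backs of Thom forms which concentrate along the zero section, and the sections do not vanish on $\partial\Delta$. So the limit is a finite sum of intersection numbers, weighted by values of $\overline\Phi$. If $a_\tau<0$, then either $\varphi_\tau$ vanishes or the section at $\tau$ has no zero.
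\end{proof}

\subsection{The lift of $\pi$}

Put $\Omega_\Phi=\ell(\Theta_\Phi)$. The components of this form are theta lifts of vectors of $\pi$. They are cuspidal, because $\pi$ is not dihedral, and they lie in $\Pi^B$. This is Shimizu's theorem \cite{Sh} when $A$ is split, and the Doi--Naganuma lift when $A$ is a field (see \cite{Ro}). Formula \eqref{eichler} shows that no twist intervenes, since the primes $\p$ in it have density one.

\begin{lem}\label{nonzero}
If $\Pi^B\neq0$, then $\Omega_\Phi\neq0$ for some $\Phi$.
\end{lem}

\begin{proof}
We first show that the theta lift of $\pi$, with arbitrary Schwartz functions, is not zero. At each place, some constituent of $\pi_v|_{\mathrm{SL}_2}$ has a non-zero local lift to $\mathrm O(V_v)$. If $v$ splits in $A$, this is the local form of Shimizu's theorem. Otherwise $v$ is finite, and there are two spaces of dimension four with discriminant algebra $A_v$. By the conservation relation \cite{SZ} each constituent lifts to one of them. The two spaces are similar, so a $\mathrm{GL}_2(F_v)$-conjugate of the constituent lifts to $V_v$. At almost all places we can take the unramified constituent.

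As $\pi$ is not dihedral, the product of these constituents is realized by restrictions of forms in $\pi$ \cite{LL}, and its lifts to smaller spaces vanish. We have $L(\mathrm{Ad}\,\pi\otimes\eta,1)\neq0$. By \cite{GQT}, Theorem 1.3(ii), in the case $m=d(n)+1$, the global lift to $\mathrm O(V)$ is non-zero. Taking Schwartz functions concentrated near $u=1$, we see that the similitude lift is non-zero as well.

By adjunction, some form in $\Pi^B$ has a lift with a non-zero Whittaker function. Here we view $\Pi^B$ on $\mathrm{GSO}(V)$, with central character $\eta$. Unfolding shows that the period over $\mathrm{SO}(x^\perp)$ is non-zero on $\Pi^B$ for some anisotropic $x$. At an indefinite place this subgroup is a diagonal $\mathrm{PGL}_2(\R)$, and the period restricts to the invariant pairing of the discrete series with itself. This pairing is non-zero on the vectors of weights $2$ and $-2$. Hence some $\omega\in\HH_B\otimes\C$ has a non-zero integral over the cycle defined by $X_x\times\mathrm{SO}(x^\perp)(\widehat F)$.

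By \cite{KM}, $\Lambda_\Phi=\int_{\Sh_H}\Theta_\Phi\wedge\omega$ is holomorphic, and $\Lambda_\Phi^1$ is the integral of $\omega$ over the special cycles, weighted as in \eqref{coefficient}. By Witt's theorem, two anisotropic lines $x,x'$ are conjugate if and only if $Q(x)/Q(x')$ is a similitude factor. This is automatic at the real places. By the Hasse--Minkowski theorem, distinct $G(F)$-orbits of lines therefore lie in distinct $G(\widehat F)$-orbits. These orbits are open. So $\Lambda_\Phi^1\neq0$ when $\Phi$ is the characteristic function of a small neighbourhood of $(x,Q(x)^{-1})$.

By \eqref{eichler} and the Chebotarev theorem, $\Lambda_\Phi$ lies in $\pi+\pi\otimes\eta$. Multiplying $\Phi$ by $\eta(u)$ twists $\Lambda_\Phi$ by $\eta$, so we may assume that its $\pi$-component is not zero. After translating $\Phi$ by some $\mathrm{diag}(a_f,1)$ we get $\int\Omega_\Phi\wedge\omega=\ell(\Lambda_\Phi)\neq0$.
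\end{proof}

\begin{prop}\label{span}
If $\Phi$ is $k$-valued, then $\Omega_\Phi\in k\HH_B$. The set of the $J(\Omega_\Phi)$, for such $\Phi$, is $J(k\HH_B^\sg)$.
\end{prop}

\begin{proof}
Let $Z$ be a compact $n$-cycle. By \eqref{transgression} and Stokes' formula, $\int_Z\Theta_\Phi^a$ is independent of the $|a_\tau|$. Lemmas \ref{limit} and \ref{rational} give $\int_Z\Omega_\Phi\in k$, which is the first assertion.

At $v\in\Sigma$ the $1$-forms attached to $\Pi_v$ have a basis $e_+,e_-$ such that $t_v^*e_\pm=\pm e_\pm$, with $e_++e_-$ of type $(1,0)$ and $e_+-e_-$ of type $(0,1)$. Let $v,v'\in\Sigma$ lie above $\tau$. The forms of type $(1,1)$ which are odd under $t_vt_{v'}$ are the multiples of $e_+\otimes e_-'-e_-\otimes e_+'$. So $\Omega_\Phi$ is the product of these vectors with a vector in the finite part of $\Pi^B$.

Expand this product. Since the pair is balanced, exactly one term has the sign $\Psi_v(-1)$ at every $v\neq w$, and its sign at $w$ is $\sg$. By Lemma \ref{equivariance}, $J$ kills the other terms. For the same reason $J(k\HH_B^\sg)$ is the image of the eigenspace containing this term. As $\Phi$ varies, the term runs through a $G(\widehat F)$-stable $k$-subspace of that eigenspace. By Lemma \ref{nonzero} and irreducibility, it runs through the whole eigenspace.
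\end{proof}

\subsection{Proof of Theorem \ref{comparison}}

We first choose the orbits $\mathscr T=\prod_\tau\mathscr T_\tau$, for both pairs and all $\lambda$ at once.

At $\tau_1$, the binary space $(N_{\tau_1},\lambda\Nm)$ over $M_{\tau_1}\simeq\C$ is isometric to $(\C^2,x_1x_2)$; fix an isometry. The possible $\mathscr T_{\tau_1}$ are the one-dimensional orbits of $\mathrm{SO}(\C^2)=\C^\times$. We take the same oriented orbit, in the part $\epsilon=1$, for all our spaces. For rational $x$, the factor of $X_x$ at $\tau_1$ is a graph, so it meets only finitely many of these orbits. Since there are countably many $x$ and $\lambda$, we can arrange that no Hecke translate of $C$ meets a special cycle.

At an indefinite place $\tau\neq\tau_1$, the space $V_\tau$ is the sum of two hyperbolic planes, one for each place of $M$. For $\mathscr T_\tau$ we take a component, in the part $\epsilon=1$, of the set of oriented planes which are sums of a negative line in each.

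Let $\Xi_\Phi^a$ be the sum \eqref{coefficient} with $\varphi_{\tau_1}$ replaced by $\varphi'_{\tau_1}$.

\begin{lem}\label{unfolding}
There are a function $f_0$ on $\C^\times$, a character $\kappa$ of $(M\otimes\R)^{\times\circ}$ and a constant $c_\lambda\neq0$ such that
$$\int_C\Xi_\Phi^a=\sum_{\substack{\xi\in M,\ \Tr\xi=1\\ a_\infty\xi\gg0}}m_\Phi(a,\xi)\,f_0(a_{\tau_1}\xi),\qquad m_\Phi(a,\xi)=c_\lambda\,\kappa(a_\infty\xi)^{-1}W_\Phi(a_f\xi).$$
The function $f_0$ is the same for all our spaces, and $\kappa$ depends only on $\rho$. Each $m_\Phi(a,\xi)$ is a finite $k$-linear combination of values of $\Phi$.
\end{lem}

\begin{proof}
The group $T(F)=\TT(F)/F^\times$ acts freely on the set $N^\times/F^\times$ of lines. The map $x\mapsto\xi=\lambda\Nm x/Q(x)$ identifies the orbits of anisotropic lines with the elements of trace one in $\lambda F^\times\Nm N^\times$. Unfolding gives, with $u=a/Q(x)$,
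$$\int_C\Xi_\Phi^a=\sum_\xi O_f(x,u_f)\prod_\tau O_\tau(x,u_\tau),\qquad O_\tau(x,u)=\sum_{t\in\pi_0(T(F_\tau))}\Psi(t)\int_{t\mathscr T_\tau}\varphi_\tau(x,u),$$
where $\varphi'$ replaces $\varphi$ at $\tau_1$. We have $O_\tau(tx,u/\Nm t)=\psi(t)O_\tau(x,u)$ for $t\in\TT(F_\tau)$.

The kernel of $\Nm$ on $(N\otimes\R)^{\times\circ}$ is a connected subgroup of $\TT(F_\infty)$, so $\psi$ is trivial on it. Thus $\psi=\kappa\circ\Nm$ on $(N\otimes\R)^{\times\circ}$ for a character $\kappa$, which is determined by the archimedean components of $\rho$.

At $\tau_1$ define $f_0$ by $f_0(\lambda\Nm x)=O_{\tau_1}(x,1)=\int_{\mathscr T_{\tau_1}}\varphi'_{\tau_1}(x,1)$. It depends only on the orbit chosen for $(\C^2,x_1x_2)$. By equivariance,
$$O_{\tau_1}(x,u)=\psi_{\tau_1}(x)\,\kappa(u\Nm x)^{-1}f_0(u\lambda\Nm x).$$
The factor in front of $f_0$ is $\kappa(u)^{-1}$. This is a value of $\psi$ on $\TT(F_{\tau_1})$, hence it is $\pm1$.

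Now let $\tau\neq\tau_1$. If $V_\tau$ is definite, then $O_\tau(x,u)$ is $1$ for $u>0$ and $0$ for $u<0$. Otherwise write $x=(x_1,x_1',x_2,x_2')$, with $\Nm x=(x_1x_1',x_2x_2')$, and take $u=1$. The tautological bundle is flat along $\mathscr T_\tau\simeq\R^2$. Up to positive constants, the section has the components $e^{-\theta_i}x_i-e^{\theta_i}x_i'$. The integral over $\mathscr T_\tau$ is the degree of this map. It is $\pm\sgn(x_1x_2)$ if $\Nm x$ is positive at both places, and zero otherwise.

One other component of $T(F_\tau)$ preserves $\epsilon$. It acts by $1$ on one hyperbolic plane and by $-1$ on the other, so it reverses the degree. On this component $\Psi=-1$, because the pair is balanced. The two contributions therefore add up.

In both cases $O_\tau(x,u)$ is an integer, which vanishes unless $u\Nm x$ is positive at both places above $\tau$. When it is, equivariance gives
$$O_\tau(x,u)=O_\tau(1,1)\,\psi_\tau(x)\,\kappa(u\Nm x)^{-1},\qquad O_\tau(1,1)\in\{1,\pm2\}.$$

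Multiply the local formulas and use $\psi(x)=1$ for $x\in N^\times$. We obtain the stated terms, with $c_\lambda=\kappa(\lambda)\prod_{\tau\neq\tau_1}O_\tau(1,1)$, and $m_\Phi(a,\xi)$ is an integer multiple of $O_f(x,u_f)$. Finally, if $a_\infty\xi\gg0$ and $\xi\notin\lambda F^\times\Nm N^\times$, then $W_\Phi(a_f\xi)=0$ by \eqref{hasse}.
\end{proof}

By symmetry it is enough to prove that $\D^\sg(\K,\Psi)\subset\D^\sg(\K',\Psi')$. The first pair descends. By Proposition \ref{span}, every element of $\D^\sg(\K,\Psi)$ is therefore $J(\Omega_\Phi)$ for some $\lambda$ and some $k$-valued $\Phi$.

By Lemma \ref{asai} we may assume that $M=M'$ and $\rho\simeq\rho'$. The two pairs then share $\mathscr K$ and $\kappa$. Decompose $W_\Phi\in\mathscr K$ along the cosets of $\widehat F^\times\Nm\widehat N'^\times$. A coset contributes to some $m_\Phi(a,\xi)$ only if it contains an element $\xi\in M^\times$ with $a_\infty\xi\gg0$. In that case it contains an element $\lambda'\gg0$ of $F^\times\xi$. Lemma \ref{kirillov} thus provides finitely many spaces $V'_{\lambda_i'}$ and functions $\Phi_i'$ such that
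$$m_\Phi(a,\xi)=\sum_im_{\Phi_i'}(a,\xi)$$
for all $(a,\xi)$ occurring in Lemma \ref{unfolding}. Apply a $k$-linear projection $\C\to k$ to the values of the $\Phi_i'$. By the last assertion of that lemma the equalities persist, so we may take the $\Phi_i'$ to be $k$-valued. We now have
\begin{equation}\label{shadow}
\int_C\Xi_\Phi^a=\sum_i\int_{C_i'}\Xi_{\Phi_i'}^a\qquad\text{for all }a\in\A^\times.
\end{equation}

Choose a place $v$ of $F$ which is good for all these data and splits in $A$ and $A'$. Choose primes $\p$ and $\p'$ above $v$, in the marked factors, and chains with $\partial\Delta=\mathcal E_\p C$ and $\partial\Delta_i'=\mathcal E_{\p'}C_i'$. Formula \eqref{eichler} holds for $\Xi$ as it does for $\Theta$. Hence \eqref{shadow} remains true with $\partial\Delta$ and $\partial\Delta_i'$ in place of $C$ and $C_i'$. Put
$$f=\int_\Delta\Theta_\Phi-\sum_i\int_{\Delta_i'}\Theta_{\Phi_i'}.$$

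By \eqref{transgression} and Stokes' formula, $a_\tau\,\partial f^a/\partial a_\tau$ is an integral over the boundaries. For $\tau=\tau_1$ we have just seen that it is zero. For $\tau\neq\tau_1$ the integrand contains the $2$-form $\varphi_{\tau_1}$, which vanishes on the curves $t\mathscr T_{\tau_1}$. So $f^a$ is independent of the $|a_\tau|$. By Lemma \ref{limit}, $f$ satisfies the hypotheses of Lemma \ref{rational}. We conclude that
$$\int_\Delta\Omega_\Phi-\sum_i\int_{\Delta_i'}\Omega_{\Phi_i'}=\ell(f)\in k.$$
Dividing by the integer $\mathcal E_\p(\Pi)=\mathcal E_{\p'}(\Pi')$ gives $J(\Omega_\Phi)=\sum_iJ(\Omega_{\Phi_i'})$. The right hand side lies in $\D^\sg(\K',\Psi')$ by Proposition \ref{span}. \qed

\section{Algebraicity of Darmon's points}

In this section $K/F$ is complex at $\tau_1$ and split at one real place at least.

\subsection{The characters}

\begin{prop}\label{range}
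A ring class character $\chi$ satisfies \eqref{CM} if and only if either $\chi^2=1$, or $\chi$ has order four and
$$\Ind_K^F\chi\simeq\Ind_{F'}^F\eta_\delta$$
for a totally real quadratic extension $F'/F$ and some $\delta\in F'^\times$. If $K$ is ATR, this holds if and only if $\chi^4=1$.
\end{prop}

\begin{proof}
The group $\mathcal G=\mathrm{Gal}(K_\chi/F)$ is dihedral. Let $\sigma$ generate its group of rotations $\mathrm{Gal}(K_\chi/K)$. Let $\mathcal G_0$ be the normal subgroup generated by the products of two complex conjugations. Its fixed field is the intersection of $K_\chi$ with the union of all CM fields. So \eqref{CM} says that $\mathcal G_0$ is abelian.

A complex conjugation is a central rotation at a place split in $K$, and a reflection at the other real places. Both kinds occur, so $\mathcal G_0$ contains a reflection $c$. It also contains the conjugate $\sigma^2c$, which commutes with $c$ only if $\sigma^4=1$.

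If $\sigma^2=1$, then $\mathcal G$ is abelian. If $\sigma$ has order four, there are two classes of reflections, and each generates a Klein group. Then $\mathcal G_0$ is abelian if and only if all complex conjugations lie in the same Klein group, that is, if and only if the fixed field $F'$ of one Klein group is totally real. This is automatic when $K$ has only one complex place. Finally, the two Klein groups are exactly the subgroups from which $\Ind_K^F\chi$ is induced by a quadratic character.
\end{proof}

\subsection{Genus characters}

We need the next proposition over $F'$ as well as over $F$.

\begin{prop}\label{genus}
Let $K=F(\sqrt{D_1D_2})$ and $\sg=\sgn\tau_1(D_1)$. Then $\D^\sg[D_1,D_2]$ equals $\mathscr M(D_1)$ if $L(E^{D_2},1)\neq0$, and is zero otherwise.
\end{prop}

\begin{proof}
If $E^{D_1}$ and $E^{D_2}$ have the same root number, both sides vanish. Assume that the root numbers differ. We look for $D_3$ and $D_4$ with the following signs:
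$$\begin{array}{c|cccc}
&D_1&D_2&D_3&D_4\\ \hline
\tau_1&\sg&-\sg&-\sg&-\sg\\
\tau_j,\ j>1&\alpha_j&\beta_j&-\alpha_j&-\beta_j
\end{array}$$
The root number can be adjusted at a special place, so Theorem \ref{quoted} gives such a $D_3$ with $L(E^{D_3},1)\neq0$.

A product of three values of $e_v$ is again a value of $e_v$. We can therefore require that $\prod_ie_v(D_i)=1$ at all finite places. We also require $D_3D_4$ to be a non-square at one good place. At a real place $\prod_ie_\tau(D_i)$ is the sign of $D_1D_2D_3D_4$, which is negative only at $\tau_1$. The four root numbers thus have product $-1$, and that of $E^{D_4}$ is $+1$. By Theorem \ref{quoted} we may take $L(E^{D_4},1)\neq0$.

The table shows that the pairs $[D_1,D_2]\times[D_3,D_4]$ and $[D_1,D_3]\times[D_2,D_4]$ over $F\times F$ are balanced of sign $\sg$. Both induce to $\bigoplus_i\eta_{D_i}$. Both descend, because $\prod_ie_v(D_i)=1$ at the finite places. By Lemma \ref{product} and Theorem \ref{comparison},
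$$\D^\sg[D_1,D_2]=\D^\sg([D_1,D_2]\times[D_3,D_4])=\D^\sg([D_1,D_3]\times[D_2,D_4]).$$
By Lemma \ref{product} again, the last space is $\D^\sg[D_1,D_3]$ if $L(E^{D_2},1)\neq0$, and is zero otherwise. As $D_1D_3$ is totally negative, Lemma \ref{heegner} concludes the proof.
\end{proof}

\subsection{Characters of order four}

Let $\chi$ have order four and satisfy \eqref{CM}, and take $F'$ and $\delta$ as in Proposition \ref{range}. We have $L(E/K,\chi,s)=L(E^\delta/F',s)$. The signs of $\delta$ above a real place of $F$ are the eigenvalues of complex conjugation on $\Ind_K^F\chi$. So for each $\sg=\pm1$ there is exactly one place $w\mid\tau_1$ of $F'$ with $\sgn_w\delta=\sg$. Let $\mathscr M_w(\delta)$ be the space $\mathscr M(\delta)$ formed over $F'$, embedded by $w$.

\begin{prop}\label{quartic}
We have $\D^\sg(K,\chi)=\mathscr M_w(\delta)$.
\end{prop}

\begin{proof}
Both sides vanish if $E^\delta/F'$ has root number $+1$, so assume that it is $-1$. Let $w'$ be the other place above $\tau_1$. Let $S$ consist of the bad primes of $E/F$ and of one prime inert in $K$. We look for $\mu\in F'^\times$ such that
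\begin{itemize}
\item $\delta\mu$ is a square at the places above $S$;
\item $\delta\mu$ is positive at $w'$, and negative at the other $2d-1$ real places of $F'$.
\end{itemize}
The root number of $E^\mu/F'$ is then $(-1)^{2d-1}\cdot(-1)=+1$. By Theorem \ref{quoted} we may take $L(E^\mu/F',1)\neq0$.

The representation $\Ind_{F'}^F\eta_\mu$ is orthogonal, with image in the dihedral group of order eight. At the primes of $S$ it is isomorphic to $\Ind_K^F\chi$, so its determinant is not trivial. Hence it is $\Ind_L^F\chi'$ for a quadratic field $L/F$ and a ring class character $\chi'$ with $\chi'^4=1$. Consider the pairs
$$(K\times L,\chi\times\chi')\ \text{ over }F\times F\qquad\text{and}\qquad[\delta,\mu]\ \text{ over }F'.$$
Both induce to $\Ind_{F'}^F(\eta_\delta\oplus\eta_\mu)$.

They are balanced of sign $\sg$. Indeed $\mu$ has the sign $-\sg$ at both $w$ and $w'$, so $\tau_1$ splits in $L$ and $\chi'_{\tau_1}(-1)=-\sg$. Above $\tau_j$, for $j>1$, the signs of $\mu$ are opposite to those of $\delta$. So either $K$ and $L$ are both complex at $\tau_j$, or they are both split and $\chi,\chi'$ have opposite signs. As for the second pair, the only real place which splits in $F'(\sqrt{\delta\mu})$ is $w'$, and the sign of the character there is $\sgn_{w'}\delta=-\sg$.

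They also descend. The pairs $(K,\chi)$ and $(L,\chi')$ have the same local invariants \eqref{TS} on $S$, and trivial invariants at the other finite places. For $[\delta,\mu]$ all finite invariants are trivial, so the algebra is ramified exactly above $\tau_2,\dots,\tau_d$. It comes from the algebra over $F$ ramified at $\tau_2,\dots,\tau_d$ and, if $d$ is even, at one prime inert in $F'$.

Lemma \ref{product}, Theorem \ref{comparison}, and Proposition \ref{genus} over $F'$ now give in turn
$$\D^\sg(K,\chi)=\D^\sg(K\times L,\chi\times\chi')=\D^\sg[\delta,\mu]=\mathscr M_w(\delta).\qedhere$$
\end{proof}

\begin{theorem}\label{main}
Let $\chi$ satisfy \eqref{CM} and let $B$ be adapted. Let $Y_\chi$ be the sum of the $\chi$- and $\overline\chi$-eigenspaces of $E(K_\chi)\otimes k$. If $B$ satisfies \eqref{TS} and $L'(E/K,\chi,1)\neq0$, then the $k$-span of the points $P_\chi(\phi)$ is $Y_\chi$, and $Y_\chi\neq0$. Otherwise all the $P_\chi(\phi)$ are zero.
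\end{theorem}

\begin{proof}
The points vanish if \eqref{TS} fails. Suppose that it holds. Then the root number is $-1$, and the span of the points is $\D^+(K,\chi)\oplus\D^-(K,\chi)$.

If $\chi^2=1$, then $(K,\chi)=[D_1,D_2]$, where $D_1$ and $D_2$ have opposite signs at $\tau_1$. Apply Proposition \ref{genus} to both orderings. The span is zero unless one twist $E^{D_i}$ has analytic rank one and the other has analytic rank zero. In that case it is the line $E^{D_i}(F)\otimes k$, which is $Y_\chi$ by Theorem \ref{quoted}.

Let $\chi$ have order four. By Proposition \ref{quartic}, the span is zero unless $E^\delta/F'$ has analytic rank one. In that case $E^\delta(F')$ has rank one by Theorem \ref{quoted}, so $Y_\chi$ has dimension two by Frobenius reciprocity. Take a non-torsion point $y\in E^\delta(F')$. Let $y_+,y_-\in E(K_\chi)$ be its images under $F$-embeddings of $F'(\sqrt\delta)$ which make $\delta$ positive and negative respectively. Complex conjugation acts on $y_\pm$ by $\pm1$, so these two points form a basis of $Y_\chi$. Proposition \ref{quartic} says that $\D^\pm(K,\chi)$ is spanned by the non-zero coordinate of $y_\pm$. The span of the points is therefore $ky_+\oplus ky_-=Y_\chi$.
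\end{proof}

As in \cite{Ga}, let $K_b^+$ be the narrow ring class field attached to $b$.

\begin{cor}\label{last}
\begin{enumerate}
\item Suppose that $K$ is ATR and that $\mathrm{Gal}(K_b^+/K)$ is killed by $4$. Then the point $P_b^\beta$ of \cite{Ga}, whenever it is defined, has a non-zero multiple in $E(K_b^+)$. In particular it is algebraic.
\item There are infinitely many $(K,\chi)$, with $K$ ATR and $\chi$ of order four, for which some $P_\chi(\phi)$ is a non-zero element of $E(K_\chi)\otimes k$.
\end{enumerate}
\end{cor}

\begin{proof}
In $E(\C)\otimes k$ the point $P_b^\beta$ is a combination of its $\chi$-components, and Theorem \ref{main} applies to each of them. This proves (1).

For (2), fix a totally real quadratic extension $F'/F$. By Theorem \ref{quoted} there are infinitely many classes $\delta$ which are negative at exactly one real place, lying above $\tau_1$, and for which $E^\delta/F'$ has analytic rank one. The image of $\Ind_{F'}^F\eta_\delta$ contains $\mathrm{diag}(1,-1)$ and an antidiagonal matrix, so it is dihedral of order eight. The determinant cuts out an ATR field $K$, and the representation is $\Ind_K^F\chi$ with $\chi$ of order four.
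\end{proof}

Two questions remain open.

\begin{question}
Let $\chi$ have order four, and let $\phi$ be the parametrization of \cite{Ga}, which is holomorphic in $z_1$. Does $P_\chi(\phi)$ lie in the $\overline\chi$-eigenspace of $Y_\chi$, as the reciprocity law predicts? Our proof treats the two coordinates on Shimura curves attached to two different places of $F'$, and does not compare the resulting constants.
\end{question}

\begin{question}
The first characters which fail \eqref{CM} are the cubic ones. Is there an algebraic construction with which their Darmon points could be compared?
\end{question}

\end{document}
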